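\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\OG}{{\rm OG}}

\title[K\"ahler deformations of Hermitian symmetric spaces]{Structure of
K\"ahler deformations of compact Hermitian symmetric spaces and
application to products of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
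Hwang and Mok proved that an irreducible Hermitian symmetric space of
compact type is rigid under K\"ahler deformation. For reducible spaces
this is false, as the Hirzebruch surfaces show. We determine what
replaces rigidity: every compact K\"ahler manifold which is K\"ahler
deformation equivalent to a Hermitian symmetric space of compact type
is an iterated holomorphic fiber bundle whose fibers are the
irreducible factors. The same holds for any product of rational
homogeneous spaces of Picard number 1 different from $\OG(2,7)$. For
smooth limits of products of arbitrary Fano manifolds of Picard number
1, we obtain a tower of flat morphisms between nonsingular varieties.
As an application of the method, we show that a rationally connected
projective manifold homeomorphic to $(\BP^n)^m$ is an iterated
$\BP^n$-bundle.
\end{abstract}

\maketitle \setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

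A rational homogeneous space has no non-trivial small deformations. Its
complex structure may nevertheless jump at a special fiber of a smooth
family, and the problem of determining these jumps goes back to Kodaira
and Spencer. This problem led Hwang and Mok to the theory of varieties
of minimal rational tangents (see \cite{Hw14}). It also led them to
study the prolongations of projective varieties in \cite{HM05}, a study
continued by Fu and Hwang in \cite{FH}. For Picard number 1 the answer,
in the K\"ahler setting, is the following result of \cite{HM98} and
\cite{HM05}. The exception, the variety $\OG(2,7)$ of lines on the
5-dimensional hyperquadric, was found in \cite{PP}.

\begin{theorem}[Hwang--Mok]\label{t.HM}
Let $F$ be a rational homogeneous space of Picard number 1, different
from $\OG(2,7)$. Let $\sX \to \Delta$ be a smooth projective morphism
over the unit disc with $X_t \cong F$ for all $t \neq 0$. Then
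$X_0 \cong F$.
\end{theorem}

Among the Hermitian symmetric spaces of compact type, Theorem
\ref{t.HM} covers exactly the irreducible ones. In the reducible case
jumps do occur: $\BP^1 \times \BP^1$ degenerates to every even
Hirzebruch surface. Brieskorn \cite{Br} showed that the K\"ahler
deformations of $\BP^1 \times \BP^n$ are $\BP^n$-bundles over $\BP^1$.
More recent work in higher Picard number, such as \cite{WW},
\cite{Li18} and \cite{Li18b}, assumes that the special fiber is Fano.
Under this assumption a product remains a product by \cite{Li18}, so it
excludes all the jumps one would like to understand.

The goal of this paper is to treat the reducible case with no
positivity assumption. A {\em K\"ahler family} is a proper holomorphic
submersion over $\Delta$ all of whose fibers are connected K\"ahler
manifolds. {\em K\"ahler deformation equivalence} is the equivalence
relation generated by being two fibers of a K\"ahler family.

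\vspace{0.4cm}
{\bf Main Theorem.} {\em Let $F_1, \ldots, F_m$ be rational homogeneous
spaces of Picard number 1, different from $\OG(2,7)$. Let $X$ be a
compact K\"ahler manifold which is K\"ahler deformation equivalent to
$F_1 \times \cdots \times F_m$. Then, after renumbering the factors,
there is a sequence of morphisms of projective manifolds
$$X = X_m \to X_{m-1} \to \cdots \to X_1 \to X_0 = {\rm point}$$
such that
\begin{enumerate}
\item[(1)] $X_k \to X_{k-1}$ is a holomorphic fiber bundle with fiber
$F_k$;
\item[(2)] the associated principal $\Aut(F_k)$-bundle is topologically
trivial.
\end{enumerate}
Every K\"ahler family containing $X$ is, locally on the base, a family
of such sequences. If $X$ is Fano, then
$X \cong F_1 \times \cdots \times F_m$.}
\vspace{0.4cm}

Since $\OG(2,7)$ is not Hermitian symmetric, Main Theorem applies to
all Hermitian symmetric spaces of compact type. The bundles need not be
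holomorphically trivial (Example \ref{e.split}). The proof uses only
three properties of the factors, listed in Definition
\ref{d.admissible}. Part of the conclusion holds for arbitrary Fano
factors, which may vary in moduli.

\begin{theorem}\label{t.general}
Let $\sX \to \Delta$ be a K\"ahler family such that, for each
$t \neq 0$, the fiber over $t$ is a product of $m$ Fano manifolds of
Picard number 1. After shrinking $\Delta$, there is a factorization
$$\sX = \sX_m \to \sX_{m-1} \to \cdots \to \sX_0 = \Delta$$
in which each $\sX_k$ is smooth and projective over $\Delta$, and each
$\sX_k \to \sX_{k-1}$ is flat with reduced irreducible fibers. Over
each $t \neq 0$, these morphisms forget the factors one at a time.
\end{theorem}

Much of the proof takes place in the cohomology ring. As an
application, we obtain an analogue for products of the theorem of
Hirzebruch and Kodaira \cite{HK} on projective space.

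\begin{theorem}\label{t.HK}
Let $n_1, \ldots, n_m$ be positive integers such that
$n_1+1, \ldots, n_m+1$ have a common divisor greater than 1. A
rationally connected projective manifold homeomorphic to
$\BP^{n_1} \times \cdots \times \BP^{n_m}$ is obtained from a point by
successively projectivizing vector bundles with vanishing Chern
classes, whose ranks are $n_1+1, \ldots, n_m+1$ in some order.
\end{theorem}

Two parts of the problem of Kodaira and Spencer are not settled here.
We do not remove the K\"ahler assumption, as Siu \cite{Siu} and Hwang
\cite{Hw95} did for projective spaces and hyperquadrics. Nor do we
treat homogeneous spaces of a simple group with Picard number at least
2. Theorem \ref{t.HM} is used in the proof and is not reproved.

The strategy of the proof of Main Theorem is to show that one of the
projections survives in every limit, and to carry out an induction on
its base. A limit is uniruled, so it has an extremal ray. In Section
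\ref{s.rays}, we show that the ray belongs to one of the factors. For
any other ray, the hard Lefschetz theorem forces a space of rational
curves to have the expected dimension, and this produces a
Gromov--Witten invariant which the product does not have. In Section
\ref{s.family}, we contract the ray in the family and use the integral
cohomology to prove that the base is nonsingular. Theorem \ref{t.HM}
then identifies the fibers in codimension 1, and reductivity of their
automorphism groups identifies the rest. The ray surviving in a limit
need not be the one contracted first on the nearby fibers. This is
handled in Section \ref{s.reorder}, where condition (2) of Main Theorem
is shown to be stable under reordering. It is this condition that makes
the Gromov--Witten argument available at every stage of the induction.

Several ingredients come from earlier work. The use of the hard
Lefschetz theorem to control extremal rays in families is due to
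Wi\'sniewski \cite{Wi}, and its relation with semismall maps is studied
in \cite{dCM}. Extremal rays were first detected by symplectic
invariants by Ruan \cite{Ru}. The proof of Proposition \ref{p.marking}
is Thurston's construction \cite{Th}, Proposition \ref{p.base} adapts
an argument of Fujita \cite{Fuj}, and the Hartogs extension of
reductive structures in Proposition \ref{p.extension} is modeled on
\cite{HM98}.

\section{Towers of rigid Fano manifolds: basic properties}\label{s.towers}

A {\em projective family} is a smooth projective morphism
$f: \sX \to \Delta$ with connected fibers. From now on we denote the
fiber of a family over $t$ by $X(t)$, reserving subscripts for the
stages of a tower. The homology and cohomology groups of the fibers are
identified with those of $\sX$. Hodge numbers are constant in a
K\"ahler family. Thus if one fiber satisfies
\begin{equation}\label{e.vanishing}
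H^1(X(t), \sO) = H^2(X(t), \sO) = 0,
\end{equation}
then all fibers do. In this case all fibers are projective and their
line bundles extend to $\sX$, so the family is projective near each
point of $\Delta$.

\begin{definition}\label{d.admissible}
A Fano manifold $F$ of Picard number 1 is {\em admissible} if
\begin{enumerate}
\item[(i)] $H^1(F, T_F) = 0$;
\item[(ii)] $\Aut(F)$ is reductive;
\item[(iii)] in any projective family with $X(t) \cong F$ for all
$t \neq 0$, we have $X(0) \cong F$.
\end{enumerate}
\end{definition}

The factors in Main Theorem are admissible: (i) is Bott's vanishing
theorem, their automorphism groups are semisimple, and (iii) is Theorem
\ref{t.HM}.

\begin{proposition}\label{p.extension}
Let $\pi: \sX \to B$ be a flat projective morphism between connected
complex manifolds such that $-K_{\sX}$ is ample on every fiber. Assume
that $\pi$ is smooth outside an analytic subset $A \subset B$ of
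codimension $\geq 2$, and that one fiber is isomorphic to an admissible
Fano manifold $F$. Then $\pi$ is a holomorphic fiber bundle with fiber
$F$.
\end{proposition}

\begin{proof}
Let $B^o \subset B$ be the set of points whose fiber is isomorphic to
$F$. It is non-empty, and it is open by (i). Let $U$ be a small ball
centered at a point of the closure of $B^o$. For $N \gg 0$, a frame of
$\pi_* \sO(-NK_{\sX})$ over $U$ embeds the fibers in a projective space
$\BP^M$ by complete linear systems. It defines a holomorphic map
$\mu: U \to {\rm Hilb}(\BP^M)$. We have $U \cap B^o = \mu^{-1}(O)$,
where
$$O \cong {\rm PGL}_{M+1}/\Aut(F)$$
is the orbit of the Hilbert point of $F$. As $U \cap B^o$ is open and
non-empty, $\mu(U)$ lies in the closure of $O$ and $U \setminus B^o$ is
a proper analytic subset of $U$.

Through any point $b \in U \setminus A$ there is a small disc in
$U \setminus A$ which lies in $B^o$ except possibly at $b$. Hence
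$b \in B^o$ by (iii), and $\mu(U \setminus A) \subset O$. By (ii) and
Matsushima's theorem \cite{Ma}, $O$ is affine. By Hartogs' theorem,
$\mu|_{U \setminus A}$ extends to a holomorphic map $U \to O$, which
agrees with $\mu$ by continuity. Thus $U \subset B^o$, and consequently
$B^o = B$. Local sections of ${\rm PGL}_{M+1} \to O$ give local
trivializations of $\pi$.
\end{proof}

\begin{definition}\label{d.tower}
A holomorphic fiber bundle with fiber $F$ is {\em untwisted} if its
principal $\Aut(F)$-bundle has a continuous section. An {\em untwisted
tower} with factors $F_1, \ldots, F_m$ is a compact complex manifold
$X$ admitting a sequence
$$X = X_m \to X_{m-1} \to \cdots \to X_0 = {\rm point}$$
of untwisted bundles whose fibers are the admissible Fano manifolds
$F_1, \ldots, F_m$, in some order. When the sequence is fixed, we
number the factors so that $X_k \to X_{k-1}$ has fiber $F_k$, and we
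denote by $p_k: X \to X_k$ the projection.
\end{definition}

An untwisted tower is projective, because the relative anticanonical
bundle of each step is relatively ample. It satisfies
\eqref{e.vanishing}, and it is uniruled if $m \geq 1$.

\begin{proposition}\label{p.open}
In a K\"ahler family, the set of $t \in \Delta$ for which $X(t)$ is an
untwisted tower with factors $F_1, \ldots, F_m$ is open.
\end{proposition}

\begin{proof}
Suppose that $X(0) = X_m \to X_{m-1} \to \cdots$ is such a tower. By
Kodaira's stability theorem \cite{Kod}, a submersion of compact complex
manifolds whose fibers have $H^1(\sO) = 0$ extends to every small
deformation of its total space. So after shrinking $\Delta$, we have
submersions $\sX \to \sY \to \Delta$ extending $X_m \to X_{m-1}$, and
we may assume that both families are projective. After shrinking again,
Proposition \ref{p.extension} shows that $\sX \to \sY$ is a bundle with
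fiber $F_m$. It is untwisted because $\sY$ retracts by deformation onto
$X_{m-1}$. We conclude by induction on $m$.
\end{proof}

Now let $F = F_1 \times \cdots \times F_m$ be a product of arbitrary
Fano manifolds of Picard number 1. Put $n_i = \dim F_i$ and
$n = \dim F$. Let $h_i \in H^2(F, \Z)$ and
$\omega_i \in H^{2n_i}(F, \Z)$ be the pull-backs of the ample generator
and of the class of a point of $F_i$. In rational cohomology,
$\omega_i$ is a positive multiple of $h_i^{n_i}$. We have
$$h_i^{n_i+1} = 0, \qquad c_1(F) = r_1 h_1 + \cdots + r_m h_m$$
for positive integers $r_i$. Let $\ell_1, \ldots, \ell_m$ be the basis
of $H_2(F, \R)$ dual to $h_1, \ldots, h_m$.

\begin{definition}\label{d.marking}
Let $X$ be a projective manifold satisfying \eqref{e.vanishing}. A
{\em marking} of $X$ by $F$ is an isomorphism of graded rings
$H^*(F, \Z) \cong H^*(X, \Z)$ sending $c_1(F)$ to $c_1(X)$. We use it
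to regard $h_i$, $\omega_i$ and $\ell_i$ as classes on $X$. A marking
is {\em symplectic} if it is induced by a diffeomorphism $u: X \to F$
such that the pull-back of a K\"ahler form on $F$ can be joined to a
K\"ahler form on $X$ by a path of symplectic forms.
\end{definition}

Such a diffeomorphism automatically preserves $c_1$. In a projective
family, a symplectic marking of one fiber induces one of every fiber.

\begin{proposition}\label{p.marking}
An untwisted tower $X = X_m \to \cdots \to X_0$ has a symplectic
marking by $F_1 \times \cdots \times F_m$ with the following properties
for each $k$.
\begin{enumerate}
\item[(i)] The classes $h_1, \ldots, h_k$ form a basis of
$p_k^* H^2(X_k, \Z)$.
\item[(ii)] The classes $h_k$ and $\omega_k$ are pulled back from
classes on $X_k$ which restrict, on each fiber of $X_k \to X_{k-1}$, to
the ample generator and the class of a point.
\end{enumerate}
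\end{proposition}

\begin{proof}
A smooth section of the $k$-th principal bundle gives a diffeomorphism
$X_k \to X_{k-1} \times F_k$ over $X_{k-1}$ which is biholomorphic on
each fiber. Composing these, we get a diffeomorphism $u: X \to F$
satisfying (i) and (ii).

Say that a real 2-form $\Theta$ tames a complex structure $J$ if
$\Theta(v, Jv) > 0$ for all $v \neq 0$. Let $\theta_k$ be the pull-back
to $X_k$ of a K\"ahler form on $F_k$. It is closed, and it is K\"ahler
on the fibers of $X_k \to X_{k-1}$. If $\Theta$ tames the complex
structure of $X_{k-1}$, then by compactness the sum of $\theta_k$ and a
large multiple of the pull-back of $\Theta$ tames that of $X_k$. By
induction, the complex structure of $X$ is tamed by the pull-back under
$u$ of a product K\"ahler form on $F$. The segment joining this form to
a K\"ahler form on $X$ consists of closed taming forms, which are
symplectic.
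\end{proof}

We call a marking as in Proposition \ref{p.marking} a {\em standard
marking} of the tower.

\section{Extremal rays of a marked manifold}\label{s.rays}

By an extremal ray of a projective manifold $X$, we mean a
$K_X$-negative extremal ray $R$ of $\overline{\rm NE}(X)$. We use the
cone and contraction theorems (\cite{KM}, Theorem 3.7): $R$ contains
the class of a rational curve, and there is a morphism
$\varphi: X \to Y$ with connected fibers onto a normal projective
variety which contracts exactly the curves with class in $R$. Moreover
$\varphi^* N^1(Y) = R^{\perp}$. When $X$ is marked,
$N^1(X) = H^2(X, \R)$.

\begin{lemma}\label{l.semismall}
Let $X$ be marked by $F$ and let $\varphi: X \to Y$ be a morphism to a
projective variety. Assume that the pull-back $H = \sum a_i h_i$ of
some ample class on $Y$ has $a_i \neq 0$ for all $i$. Then every
irreducible subvariety $Z \subset X$ satisfies
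$$2 \dim Z - \dim \varphi(Z) \leq n.$$
\end{lemma}

\begin{proof}
Whatever the sign of $a_i$, multiplication by $a_i h_i$ is the raising
operator of an $\mathfrak{sl}_2$-action on $H^*(F_i, \R)$ in which
$H^d$ has weight $d - n_i$. Taking the tensor product, we see that
multiplication by $H^k$ is an isomorphism
$H^{n-k}(X, \R) \to H^{n+k}(X, \R)$ for every $k \geq 0$. Suppose that
$k := 2 \dim Z - n > \dim \varphi(Z)$. Then the non-zero class
$[Z] \in H^{n-k}(X, \R)$ is annihilated by $H^k$, a contradiction.
\end{proof}

We recall what we need about Gromov--Witten invariants of genus 0. For
$\beta \in H_2(X, \Z)$, the space of stable maps
$\overline{M}_{0,k}(X, \beta)$ has virtual dimension
$n - 3 + k - K_X \cdot \beta$, and each of its components has at least
this dimension. If all components have exactly this dimension, the
virtual class is the ordinary fundamental cycle (\cite{BF}, \cite{Be}).
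The invariants, obtained by integrating evaluation classes over the
virtual class, agree with the symplectic ones (\cite{LT}, \cite{Sie}).
Hence they depend only on the deformation class of the symplectic form
(\cite{FO}).

\begin{proposition}\label{p.dichotomy}
Let $X$ be marked by $F$ and let $R$ be an extremal ray different from
all the rays $\R_{\geq 0} \ell_i$. Then $R$ contains a class
$\beta \in H_2(X, \Z)$ with $-K_X \cdot \beta = 1$ for which some
Gromov--Witten invariant of genus 0 is non-zero.
\end{proposition}

\begin{proof}
Since $K_X \cdot \ell_i < 0$, the ray $R$ is not spanned by any
$-\ell_i$ either. So $R^{\perp}$ is none of the coordinate hyperplanes
$\ell_i^{\perp}$. The pull-backs of ample classes under the contraction
$\varphi: X \to Y$ of $R$ form an open cone in $R^{\perp}$. Therefore
Lemma \ref{l.semismall} applies to $\varphi$.

Let $\beta$ be the class of a rational curve in $R$ with minimal degree
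$e = -K_X \cdot \beta \geq 1$. Every component of a stable map of class
$\beta$ is contracted by $\varphi$. By the minimality of $e$, each point
of $M := \overline{M}_{0,0}(X, \beta)$ is a map from $\BP^1$ which is
birational onto its image. Thus $M$ is a non-empty projective scheme,
its universal curve $U \to M$ is a $\BP^1$-fibration, and
$\overline{M}_{0,2}(X, \beta) = U \times_M U$. By bend-and-break
(\cite{KM}, Lemma 1.9), the evaluation morphism
$$ {\rm ev} = ({\rm ev}_1, {\rm ev}_2): U \times_M U \to X \times X$$
has finite fibers outside the diagonal.

Let $M'$ be an irreducible component of $M$ and let $Z \subset X$ be
the irreducible variety swept out by its curves. The part of
$U \times_M U$ over $M'$ is mapped generically finitely onto an
irreducible subvariety of $Z \times_Y Z$ which dominates $\varphi(Z)$.
Hence
$$(n + e - 3) + 2 \; \leq \; \dim M' + 2 \; \leq \;
2 \dim Z - \dim \varphi(Z) \; \leq \; n.$$
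It follows that $e = 1$ and that every component of
$\overline{M}_{0,2}(X, \beta)$ has the virtual dimension $n$. As
${\rm ev}$ is generically finite on each component, an ample class $A$
on $X$ satisfies
$$\int_{[\overline{M}_{0,2}(X, \beta)]^{\rm vir}}
({\rm ev}_1^* A + {\rm ev}_2^* A)^n > 0.$$
The left-hand side is a linear combination of two-point invariants of
class $\beta$, so one of them is non-zero.
\end{proof}

\begin{theorem}\label{t.rays}
If $X$ has a symplectic marking by $F$, then every extremal ray of $X$
is one of the rays $\R_{\geq 0} \ell_i$.
\end{theorem}

\begin{proof}
Suppose that $R$ is another extremal ray and take $\beta \in R$ from
Proposition \ref{p.dichotomy}. Then $F$ has a non-zero invariant of
class $\beta$, so $\beta$ is represented by an effective curve on $F$.
Thus the integers $h_i \cdot \beta$ are non-negative. From
$\sum r_i \, (h_i \cdot \beta) = 1$ we get $\beta = \ell_i$ in
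$H_2(X, \R)$ for some $i$, a contradiction.
\end{proof}

\begin{definition}\label{d.contraction}
Let $X$ be marked by $F$. An {\em $\ell_i$-contraction} is a morphism
$\pi: X \to Y$ with connected fibers onto a projective variety such
that the pull-back $H$ of some ample class satisfies
$H \cdot \ell_i = 0$, and every curve contracted by $\pi$ has class in
$\R_{>0} \ell_i$.
\end{definition}

\begin{proposition}\label{p.equidim}
Every irreducible component $Z$ of a fiber of an $\ell_i$-contraction
has dimension $n_i$ and satisfies $\omega_i \cdot Z \geq 1$.
\end{proposition}

\begin{proof}
The class $H$ is a linear combination of the $h_j$ with $j \neq i$, so
$H^{n - n_i + 1} = 0$. Thus $\dim Y \leq n - n_i$ and
$d := \dim Z \geq n_i$. All curves on $Z$ have class in
$\R_{>0} \ell_i$. Hence $h_j$ is numerically trivial on $Z$ for
$j \neq i$, and an ample class $A = \sum c_j h_j$ on $X$ has $c_i > 0$.
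Then
$$0 < A^d \cdot Z = c_i^d \, h_i^d \cdot Z.$$
Since $h_i^{n_i+1} = 0$, we get $d = n_i$, and the integer
$\omega_i \cdot Z$ is positive.
\end{proof}

\section{Contraction of an extremal ray in a family}\label{s.family}

In this section, $f: \sX \to \Delta$ is a projective family whose
fibers satisfy \eqref{e.vanishing}, and $R$ is an extremal ray of
$X(0)$. The following is standard. We include the proof since we need
to know the contracted curves on all fibers.

\begin{proposition}\label{p.relative}
After shrinking $\Delta$, the morphism $f$ factors into projective
morphisms
$$\sX \stackrel{\pi}{\longrightarrow} \sY
\stackrel{g}{\longrightarrow} \Delta$$
such that $\sY$ is normal, $\pi$ is surjective with connected fibers,
the pull-back of a $g$-ample class lies in $R^{\perp}$, and $\pi$
contracts exactly the curves with class in $R$. The line bundle
$-K_{\sX}$ is ample on the fibers of $\pi$.
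\end{proposition}

\begin{proof}
Let $\varphi$ be the contraction of $R$ on $X(0)$. Choose line bundles
$D_j$ on $X(0)$ which form a basis of $R^{\perp}$ and are pull-backs of
very ample line bundles under $\varphi$. After replacing them by
multiples, each $D_j - K_{X(0)}$ is ample, so that
$H^1(X(0), D_j) = 0$ by Kodaira vanishing. Extend $D_j$ to $\sX$. Its
sections on $X(0)$ extend to a neighborhood, so after shrinking
$\Delta$ each $D_j$ is globally generated.

Let $\pi$ be the Stein factorization of the morphism over $\Delta$
defined by $\sum D_j$. A curve $C$ in a fiber of $f$ is contracted by
$\pi$ if and only if $D_j \cdot C = 0$ for all $j$, that is,
$[C] \in R \cup (-R)$. An $f$-ample class excludes $[C] \in -R$.
Finally, on a fiber of $\pi$ the bundle $-K_{\sX}$ is numerically a
positive multiple of an $f$-ample bundle.
\end{proof}

By a {\em general fiber} of $\pi$ we mean a fiber over a point of the
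dense open subset of $\sY$ where $\sY$ is nonsingular and $\pi$ is
smooth. A general fiber $\Phi \subset X(t)$ has trivial normal bundle
in $\sX$, so $K_{\Phi} = K_{X(t)}|_{\Phi}$.

\begin{proposition}\label{p.base}
In Proposition \ref{p.relative}, assume that the fibers of $f$ are
marked by $F$, that $R = \R_{\geq 0} \ell_i$, and that a general fiber
$\Phi$ of $\pi$ satisfies $\omega_i \cdot \Phi = 1$. Then
$g: \sY \to \Delta$ is a projective family, and $\pi$ is flat with
reduced irreducible fibers.
\end{proposition}

\begin{proof}
The restriction of $\pi$ to each $X(t)$ is an $\ell_i$-contraction. By
Proposition \ref{p.equidim}, all fibers of $\pi$ have pure dimension
$n_i$. The fibers of a proper equidimensional morphism onto a normal
space form an analytic family of cycles $\sum m_a Z_a$ (\cite{Ba}).
Here the $Z_a$ are the components of the fiber over $y \in \sY$. The
positive integer $m_a$ is the degree of the finite map of germs
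$\pi: (T, z) \to (\sY, y)$, where $z$ is a general point of $Z_a$ and
$T \subset \sX$ is a submanifold of dimension $\dim \sY$ transversal to
$Z_a$ at $z$.

All these cycles are homologous to $\Phi$. Hence
$$\sum_a m_a \, (\omega_i \cdot Z_a) = 1.$$
As $\omega_i \cdot Z_a \geq 1$ by Proposition \ref{p.equidim}, there is
a single component and its multiplicity is 1. Then
$(T, z) \to (\sY, y)$ is finite of degree 1 onto a normal germ, so it
is an isomorphism. Thus $\sY$ is nonsingular at $y$ and $\pi$ is a
submersion at $z$.

Since $f = g \circ \pi$ is a submersion, so is $g$. An equidimensional
morphism between manifolds is flat with Cohen--Macaulay fibers. These
fibers are generically reduced, hence reduced.
\end{proof}

\section{Reordering a tower}\label{s.reorder}

In this section, $X = X_m \to \cdots \to X_0$ is an untwisted tower
with a standard marking, and $\pi: X \to Y$ is an $\ell_i$-contraction
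for some $i$. We show that the factor $F_i$ can be moved to the top of
the tower.

\begin{lemma}\label{l.fiber}
Let $\Phi$ be a nonsingular fiber of $\pi$ with
$K_{\Phi} = K_X|_{\Phi}$. Then $p_i$ maps $\Phi$ isomorphically onto a
fiber of $X_i \to X_{i-1}$. In particular, $\omega_i \cdot \Phi = 1$.
\end{lemma}

\begin{proof}
Every curve $C \subset \Phi$ has $h_j \cdot C = 0$ for $j \neq i$ and
$h_i \cdot C > 0$. By Proposition \ref{p.marking} (i), $p_{i-1}$ is
constant on $\Phi$ and $p_i$ is finite on $\Phi$. As
$\dim \Phi = n_i$, we obtain a finite surjective morphism
$\nu: \Phi \to F_i$ onto a fiber of $X_i \to X_{i-1}$. We have the
numerical equivalences
$$-K_{\Phi} \; \equiv \; \sum_j r_j h_j|_{\Phi} \; \equiv \;
r_i h_i|_{\Phi} \; \equiv \; \nu^*(-K_{F_i}).$$
So the ramification divisor of $\nu$ is numerically trivial, hence
empty. Since $F_i$ is simply connected and $\Phi$ is connected, $\nu$
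is an isomorphism.
\end{proof}

\begin{proposition}\label{p.reorder}
Assume that $Y$ is normal. Then $p_{i-1}$ factors through a morphism
$q: Y \to X_{i-1}$, and the following hold.
\begin{enumerate}
\item[(i)] The morphism
$(\pi, p_i): X \to Y \times_{X_{i-1}} X_i$ is an isomorphism. In
particular, $Y$ is nonsingular and $\pi$ is an untwisted bundle with
fiber $F_i$.
\item[(ii)] $Y$ is an untwisted tower with factors $F_j$, $j \neq i$.
\end{enumerate}
\end{proposition}

\begin{proof}
The morphism $p_{i-1}$ is constant on the fibers of $\pi$, and
$\pi_* \sO_X = \sO_Y$. This gives $q$. The fiber product in (i) is an
$F_i$-bundle over $Y$, so it is normal. The morphism $(\pi, p_i)$ is
finite, because a curve contracted by $\pi$ has $h_i \cdot C > 0$ and
is not contracted by $p_i$. It is birational by Lemma \ref{l.fiber}
applied to a general fiber. This proves (i). It also shows that for
$j \neq i$ we have $h_j = \pi^* h'_j$ for a class
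$h'_j \in H^2(Y, \R)$, since $h_j$ vanishes on the simply connected
fibers of $\pi$.

For (ii), let $U \subset X_{i-1}$ be a small ball and let
$s: U \to X_i$ be a holomorphic section. For $k \geq i$, let $X_{k,s}$
be the inverse image of $s(U)$ in $X_k$. By (i), $\pi$ identifies
$X_{m,s}$ with $q^{-1}(U)$. We get a sequence of bundles
\begin{equation}\label{e.local}
q^{-1}(U) \cong X_{m,s} \to X_{m-1,s} \to \cdots \to X_{i,s} \cong U
\end{equation}
with fibers $F_m, \ldots, F_{i+1}$.

A compact curve $C \subset X_{m,s}$ is contracted by $p_i$, because $U$
contains no compact curve. So it is contracted by $p_k$ if and only if
$h_j \cdot C = 0$ for $i < j \leq k$. Consequently, two points of
$q^{-1}(U)$ have the same image in $X_{k,s}$ if and only if they are
joined by a chain of compact curves in $q^{-1}(U)$ on which
$h'_{i+1}, \ldots, h'_k$ have degree 0. This condition does not involve
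$s$. Two surjective submersions with the same fibers differ by a unique
isomorphism of their targets. Therefore the sequences \eqref{e.local}
glue to a sequence
$$Y = Y_m \to Y_{m-1} \to \cdots \to Y_i = X_{i-1},$$
in which $Y_k \to Y_{k-1}$ is a bundle with fiber $F_k$.

It remains to see that these bundles are untwisted. By construction,
the submersion $X \to Y_k \times_{X_{i-1}} X_i$ has the same fibers as
$p_k$. This gives compatible isomorphisms
$$X_k \cong Y_k \times_{X_{i-1}} X_i, \qquad i \leq k \leq m.$$
So for $k > i$, the bundle $X_k \to X_{k-1}$ is the pull-back of
$Y_k \to Y_{k-1}$ under $X_{k-1} \to Y_{k-1}$. The last map has a
continuous section, since it is a pull-back of the untwisted bundle
$X_i \to X_{i-1}$. Pulling back by this section, we see that the
principal bundle of $Y_k \to Y_{k-1}$ is topologically a pull-back of
that of $X_k \to X_{k-1}$. Hence it is topologically trivial.
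\end{proof}

\section{Proof of Main Theorem}\label{s.main}

We prove the following stronger statement, which is suited to
induction.

\begin{theorem}\label{t.closed}
Let $f: \sX \to \Delta$ be a K\"ahler family one of whose fibers is an
untwisted tower with factors $F_1, \ldots, F_m$. Then every point of
$\Delta$ has a neighborhood over which $f$ is a composition of
untwisted bundles with fibers $F_1, \ldots, F_m$, in some order. In
particular, every fiber of $f$ is an untwisted tower with these
factors.
\end{theorem}

\begin{proof}
We use induction on $m$, the case $m = 0$ being trivial. Let
$\Omega \subset \Delta$ be the set of $t$ for which $X(t)$ is an
untwisted tower with the given factors. It is non-empty, and it is open
by Proposition \ref{p.open}. It suffices to prove the assertion at each
point of the closure of $\Omega$, for this will also show that $\Omega$
is closed. We may assume that the point is $0$ and that the family is
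projective.

Uniruledness is invariant in a projective family (\cite{Fk},
\cite{Le}). So $X(0)$ is uniruled and has an extremal ray $R$. Shrink
$\Delta$ and let
$\sX \stackrel{\pi}{\to} \sY \stackrel{g}{\to} \Delta$ be given by
Proposition \ref{p.relative}. The open set $g^{-1}(\Omega)$ is still
non-empty, so we can choose a general fiber $\Phi$ of $\pi$ contained
in $X(s)$ for some $s \in \Omega$.

Fix a tower structure and a standard marking on $X(s)$, and transport
this symplectic marking to all fibers. By Theorem \ref{t.rays} applied
to $X(0)$, we have $R = \R_{\geq 0} \ell_i$ for some $i$. Then
$\pi|_{X(s)}$ is an $\ell_i$-contraction, and
$\omega_i \cdot \Phi = 1$ by Lemma \ref{l.fiber}. By Proposition
\ref{p.base}, $g$ is a projective family and $\pi$ is flat. In
particular, $Y(s)$ is nonsingular. By Proposition \ref{p.reorder},
$X(s) \to Y(s)$ is an untwisted bundle with fiber $F_i$, and $Y(s)$ is
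an untwisted tower with the remaining $m-1$ factors.

Let $A \subset \sY$ be the analytic set of critical values of $\pi$.
Since $f$ and $g$ are submersions, $A \cap Y(t)$ is the set of critical
values of $X(t) \to Y(t)$. It is nowhere dense in $Y(t)$ for every $t$,
and it is empty for $t = s$. Thus $g(A)$ is a proper analytic subset of
$\Delta$, hence discrete, and $A$ has codimension $\geq 2$ in $\sY$. By
Proposition \ref{p.extension}, $\pi$ is a bundle with fiber $F_i$. It
is untwisted because $\sY$ retracts by deformation onto $Y(s)$. We
conclude by applying the induction hypothesis to $g$.
\end{proof}

\begin{proposition}\label{p.Fano}
An untwisted tower which is a Fano manifold is the product of its
factors.
\end{proposition}

\begin{proof}
Give the tower $X$ a standard marking. The cone $\overline{\rm NE}(X)$
has dimension $m$ and is generated by extremal rays. By Theorem
\ref{t.rays}, all the rays $\R_{\geq 0} \ell_i$ must occur. Let
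$X \to Y$ be the contraction of $\R_{\geq 0} \ell_1$. Proposition
\ref{p.reorder} gives $X \cong Y \times F_1$, where $Y$ is an untwisted
tower. As $Y$ is again Fano, we conclude by induction.
\end{proof}

\begin{proof}[Proof of Main Theorem]
The factors are admissible, so their product is an untwisted tower.
Apply Theorem \ref{t.closed} along a chain of K\"ahler families joining
the product to $X$, and then to any K\"ahler family containing $X$. The
last assertion is Proposition \ref{p.Fano}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.general}]
The fibers satisfy \eqref{e.vanishing}, so we may assume that the
family is projective. If $m \geq 1$, then $X(0)$ is uniruled. Choose an
extremal ray $R$ of $X(0)$ and let $\pi: \sX \to \sY$ be given by
Proposition \ref{p.relative}.

For any $t \neq 0$, the product decomposition of $X(t)$ defines a
symplectic marking of all fibers. By Theorem \ref{t.rays}, $R$ is
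spanned by one of the classes $\ell_i$ of this marking. Hence
$\pi|_{X(t)}$ has the same fibers as the projection forgetting the
$i$-th factor. Taking $t$ such that $X(t)$ contains a general fiber
$\Phi$ of $\pi$, we get $\omega_i \cdot \Phi = 1$. By Proposition
\ref{p.base}, $\sY \to \Delta$ is a projective family and $\pi$ is flat
with reduced irreducible fibers. For each $t \neq 0$, the manifold
$Y(t)$ is then the product of the remaining $m-1$ factors of $X(t)$. We
conclude by induction on $m$.
\end{proof}

\section{Application to products of projective spaces}\label{s.application}

For projective spaces, Main Theorem takes the following form. It
extends Brieskorn's theorem on $\BP^1 \times \BP^n$ to any number of
factors of any dimensions.

\begin{corollary}\label{c.projective}
A compact K\"ahler manifold which is K\"ahler deformation equivalent to
$\BP^{n_1} \times \cdots \times \BP^{n_m}$ is obtained from a point by
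successively projectivizing topologically trivial holomorphic vector
bundles, whose ranks are $n_1+1, \ldots, n_m+1$ in some order.
\end{corollary}

\begin{proof}
A topologically trivial holomorphic principal ${\rm PGL}_r$-bundle is
covered by the trivial topological ${\rm SL}_r$-bundle. This finite
unramified covering inherits the structure of a holomorphic principal
bundle. Now apply Main Theorem.
\end{proof}

\begin{example}\label{e.split}
The following familiar construction gives many non-trivial towers. Let
$B$ be any manifold as in Main Theorem and let
$$0 \to S \to \sO_B^{\oplus r} \to Q \to 0$$
be an exact sequence of vector bundles with $\det Q$ non-trivial.
Multiplying the extension class by $t$, we obtain a projective family
with general fiber $B \times \BP^{r-1}$ whose special fiber is the
bundle of lines $\BP(S \oplus Q)$. Take a curve $C \subset B$ on which
$\det Q$ has positive degree. On its normalization, $S \oplus Q$ has
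degree 0 and is not semistable, so the relative anticanonical bundle of
$\BP(S \oplus Q)$ is not nef. When $B$ is homogeneous and $Q$ is a line
bundle, the section $\BP(Q)$ has normal bundle $S \otimes Q^{-1}$, of
negative degree on $C$. In this case the tangent bundle of the special
fiber is not nef, so the special fiber is not homogeneous.
\end{example}

Finally we prove Theorem \ref{t.HK}, in which no family is given. The
divisibility of the canonical class takes the place of the symplectic
marking.

\begin{lemma}\label{l.c1}
A rationally connected projective manifold $X$ homeomorphic to
$F = \BP^{n_1} \times \cdots \times \BP^{n_m}$ has a marking by $F$.
\end{lemma}

\begin{proof}
This is the computation of \cite{HK}. We have $H^q(X, \sO) = 0$ for all
$q > 0$. A homeomorphism preserves the Stiefel--Whitney classes and, by
Novikov's theorem, the rational Pontryagin classes. The first fact
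allows us to write $c_1(X) = \sum (n_i + 1 + 2 s_i) h_i$ with
$s_i \in \Z$. The second fact and the Riemann--Roch formula give
$$1 = \chi(X, \sO) = \int_X e^{c_1(X)/2} \hat{A}(X)
= \pm \prod_{i=1}^m \binom{s_i + n_i}{n_i}.$$
Each factor is an integer, hence equal to $\pm 1$. Therefore $s_i = 0$
or $s_i = -n_i - 1$, and the coefficient of $h_i$ in $c_1(X)$ is
$\pm(n_i+1)$. We correct the signs by the automorphisms
$h_i \mapsto -h_i$ of the ring $H^*(F, \Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.HK}]
By Lemma \ref{l.c1}, it suffices to prove the assertion for a
rationally connected projective manifold $X$ marked by
$\BP^{n_1} \times \cdots \times \BP^{n_m}$. We use induction on $m$.

By assumption, $c_1(X)$ is divisible by an integer greater than 1. So
no integral class has anticanonical degree 1. By Proposition
\ref{p.dichotomy}, an extremal ray of $X$ is spanned by some $\ell_i$.
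Its contraction $\pi: X \to Y$ has fibers of pure dimension $n_i$ by
Proposition \ref{p.equidim}. On a general fiber $\Phi$, the class $h_i$
is ample and $-K_{\Phi} \equiv (n_i+1) h_i$. By \cite{KO}, the pair
$(\Phi, h_i)$ is $(\BP^{n_i}, \sO(1))$.

Lemma 2.12 of \cite{Fuj} says that an equidimensional morphism from a
projective manifold onto a normal variety, whose general fiber is a
projective space on which a given ample line bundle restricts to
$\sO(1)$, is the projectivization of a vector bundle over a nonsingular
base. We apply it to the sum of $h_i$ and the pull-back of a
sufficiently ample class on $Y$. Thus $Y$ is nonsingular and
$X = \BP(E)$, where we may normalize $E$ so that
$h_i = c_1(\sO_{\BP(E)}(1))$.

The classes $1, h_i, \ldots, h_i^{n_i}$ form a basis of $H^*(X, \Z)$
over $H^*(Y, \Z)$, and the Chern classes of $E$ are, up to sign, the
coordinates of $h_i^{n_i+1}$ in this basis. Since $h_i^{n_i+1} = 0$,
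they all vanish. It follows that
$$H^*(Y, \Z) \cong H^*(X, \Z)/(h_i), \qquad
\pi^* c_1(Y) = c_1(X) - (n_i+1) h_i.$$
Hence $Y$ is marked by the product of the $\BP^{n_j}$ with $j \neq i$.
It is rationally connected, so the induction hypothesis applies to it.
\end{proof}

\end{document}
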